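\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\K}{{\mathbb K}}
\newcommand{\hb}{[[\hbar]]}
\newcommand{\ot}{\otimes}
\newcommand{\lon}{\longrightarrow}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Inn}{\mathsf{Inn}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\DY}{\mathsf{DY}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\LB}{\mathcal{L}\mathit{ieb}}
\newcommand{\wLB}{\widehat{\mathcal{L}\mathit{ieb}}}
\newcommand{\Assb}{\mathcal{A}\mathit{ssb}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\out}{\mathfrak{out}}
\newcommand{\fG}{{\mathfrak G}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
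\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\sip}{\smallskip}

\begin{document}
\sloppy

\title[Quantization and the associator]{The dependence of Etingof--Kazhdan quantization\\ on the associator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Merkulov and Willwacher showed that universal quantizations of Lie bialgebras, and the formality maps which extend them, form a torsor over the Grothendieck--Teichm\"uller group. We prove that the Etingof--Kazhdan construction is itself an isomorphism of torsors: every universal quantization comes from exactly one Drinfeld associator.

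\sip

The associator can be recovered from a single Hopf algebra. We give a Lie bialgebra with six generators and four relations whose quantizations for different associators are pairwise non-isomorphic.

\sip

In finite dimension the opposite holds. All universal quantizations of a finite-dimensional Lie bialgebra over a field of characteristic zero are isomorphic as Hopf algebras.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{\bf Introduction}

\subsection{The role of the associator}
Drinfeld asked in \cite{D3} whether Lie bialgebras can be quantized by universal formulas. Etingof and Kazhdan \cite{EK1,EK2} attached such a quantization $Q_\Phi$ to every associator $\Phi$. Merkulov and Willwacher \cite{MW1} lifted $Q_\Phi$ to a universal formality map
$$
F_\Phi:\Assb_\infty\lon \mathcal D\wLB_\infty
$$
and computed its deformation complex in terms of graphs. They concluded that the homotopy classes of formality maps form a torsor over the Grothendieck--Teichm\"uller group. Associators form a torsor over the same group, so the two sets are in bijection.

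That argument does not follow $Q_\Phi$ as $\Phi$ varies. It therefore does not decide whether the particular map $\Phi\mapsto Q_\Phi$ is injective or surjective. Nor does it say whether the Hopf algebra attached to a given Lie bialgebra can depend on $\Phi$. We answer these questions here.

Let $\fG$ be the Lie algebra with generators $e,a,b,x,y,z$ and relations
$$
[e,a]=a,\qquad [e,b]=b,\qquad [a,x]=0,\qquad [b,y]=0 .
$$
It is a Lie bialgebra with
$$
\delta e=\delta a=\delta b=0,\qquad \delta x=x\wedge a,\qquad \delta y=y\wedge b,\qquad \delta z=z\wedge(a+b)+x\wedge y .
$$
We write $\Out$ for the group of automorphisms of the completed prop $\wLB$ which are trivial in genus zero, modulo inner ones (see \S\ref{ss:univ}).

\subsection{Main Theorem}\label{main}
{\em Let $\K$ be a field of characteristic zero.}

\sip

(i) {\em The map $\Phi\mapsto Q_\Phi$ is a bijection from the set of Drinfeld associators over $\K$ to the set of equivalence classes of universal quantizations of Lie bialgebras. Likewise $\Phi\mapsto F_\Phi$ is a bijection onto the set of homotopy classes of universal formality maps. Both maps are equivariant with respect to a canonical anti-isomorphism of groups $GRT_1\to\Out$.}

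\sip

(ii) {\em Two universal quantizations $Q,Q'$ are equivalent if and only if $Q(\fG)$ and $Q'(\fG)$ are isomorphic Hopf algebras over $\K\hb$. In particular, $Q_\Phi(\fG)\cong Q_{\Phi'}(\fG)$ only if $\Phi=\Phi'$.}

\sip

(iii) {\em Let $\fg$ be a finite-dimensional Lie bialgebra over $\K$. For any two universal quantizations $Q,Q'$ there is an isomorphism of Hopf algebras $Q(\fg)\to Q'(\fg)$ equal to the identity modulo $\hbar$.}

\medskip

We fix the normalization of the classical limit, so the rescaling factor $\K^*$ of \cite{MW1} does not appear. By \cite[Theorem 1.1]{EH}, item (i) also classifies the universal quantizations of quasi-Lie bialgebras, up to equivalence and twist, by associators.

The arXiv version of \cite{EK2} announces, after its Theorem 1.2, that different associators give isomorphic functors. Enriquez \cite{E} later treated the dependence on $\Phi$ as an open problem, and recorded that independence was known for Kac--Moody algebras (see \cite{EK6}) and for non-degenerate triangular Lie bialgebras. Item (ii) shows that the announced statement fails. Item (iii) shows that it holds for each finite-dimensional Lie bialgebra separately. An analogue of the equivariance in (i), for Tamarkin's formality morphisms of Hochschild cochains, is due to Dolgushev and Paljug \cite{DP}.

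Items (i) and (ii) rest on an explicit presentation of $Q_\Phi(\fG)$, obtained in \S\ref{s:example}. It involves two group-like elements, which turn out to be the monodromies, computed with $\Phi$, of a Fuchsian connection with residues $a$ and $b$. This way of encoding an associator by an automorphism of a free Lie algebra goes back to \cite{D2} and was developed in \cite{AET}. Free Lie algebras on Lie coalgebras were used as test objects for quantization in \cite{E}. Surjectivity in (i) then follows by counting dimensions with the help of \cite{MW2,Wi1,Wi2}.

For item (iii), treated in \S\ref{s:fd}, we start from Drinfeld's theorem \cite{D1,D2} that on a finite-dimensional double any two associators differ by an invariant twist. The new point is that the twist can be chosen so that it does not change the Verma coalgebra of any Lagrangian subalgebra.

Two things are not proved here. We do not compare the anti-isomorphism in (i) with the identification of the same two groups given by graph complexes. We also do not claim that the isomorphisms in (iii) can be chosen naturally in $\fg$; by (i), they cannot come from universal formulas unless $Q$ and $Q'$ are equivalent.

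\subsection{Some notation}
Lie bialgebras are concentrated in homological degree zero. Over $\K\hb$ they are assumed topologically free, and all algebraic constructions over $\K\hb$ are $\hbar$-adically completed. The sign $\equiv$ means congruence modulo $\hbar$ unless another modulus is given. We put $u\wedge v=u\ot v-v\ot u$, use Sweedler's notation, and write $S$ for the antipode. The symmetric algebra of $V$ is $\odot^\bullet V$. The free Lie algebra on $a,b$ is $\ff$, and $c=a+b$.

\section{\bf Associators and universal quantizations}

This section collects the known results that we use.

\subsection{Associators}\label{ss:ass}
An associator is a group-like series $\Phi(A,B)\in\K\langle\langle A,B\rangle\rangle$ satisfying Drinfeld's inversion, pentagon and hexagon equations, the last with braiding $e^{t/2}$. Its logarithm has no linear term. By \cite[\S5]{D2}, associators exist over $\K$, and the prounipotent group $GRT_1$ acts on them freely and transitively by
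$$
\Phi*g=\Phi(gAg^{-1},B)\,g=g\,\Phi(A,g^{-1}Bg),\qquad g=g(A,B)\in GRT_1 .
$$
The group law is given by the same formula.

The Lie algebra of $GRT_1$ is $\prod_{w\geq3}\grt^w$. An element $\psi\in\grt^w$ is a Lie polynomial of degree $w$ in $A,B$. It satisfies the linearized pentagon equation and
\begin{equation}\label{eq:grt}
\psi(A,B)=-\psi(B,A),\qquad \psi(A,B)+\psi(B,C)+\psi(C,A)=0\quad\text{if } A+B+C \text{ is central}.
\end{equation}
If $g\in GRT_1$ equals $1$ in degrees $<w$, then its part of degree $w$ lies in $\grt^w$. The one-parameter subgroup generated by $\psi$ is written $\Exp(s\psi)=1+s\psi+\cdots$. The associators $\Phi_s=\Phi*\Exp(s\psi)$ satisfy
\begin{equation}\label{eq:flow}
\frac{d\Phi_s}{ds}=\psi\,\Phi_s+D_\psi\Phi_s,
\end{equation}
where $D_\psi$ is the derivation $A\mapsto0$, $B\mapsto[B,\psi]$.

\subsection{Universal quantizations}\label{ss:univ}
Let $\LB$ be the prop of Lie bialgebras, with generators $\mu$ and $\delta$. A {\em universal quantization} $Q$ is a bialgebra structure on $\odot^\bullet\fg\hb$, where $\fg$ is the generating object of $\LB$, with the following properties. The unit and counit are the standard ones. The coefficients of $\hbar^k$ in the product and coproduct are given by elements of $\LB$ with exactly $k$ cobrackets. Modulo $\hbar$ one gets $U\fg$, and $\Delta-\Delta^{op}=\hbar\delta$ on $\fg$ modulo $\hbar^2$. Two quantizations are {\em equivalent}, $Q\sim Q'$, if they are conjugate by a series $1+\sum_{k\geq1}\hbar^k\xi_k$ of the same kind.

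Each $Q$ is a functor from Lie bialgebras over $\K\hb$ to Hopf algebras. For $\fg$ defined over $\K$ we put $Q(\fg)=Q(\fg\hb)$.

Let $\Aut$ be the group of automorphisms of the genus completed prop $\wLB$ of the form
$$
\theta(\mu)=\mu+\sum_{k\geq1}\mu_k,\qquad \theta(\delta)=\delta+\sum_{k\geq1}\delta_k,
$$
with $\mu_k,\delta_k$ of genus $k$. Let $\Inn\subset\Aut$ be the normal subgroup of conjugations by elements $1+\sum_{k\geq1}\xi_k$, with $\xi_k\in\LB(1,1)$ of genus $k$. Put $\Out=\Aut/\Inn$.

For a Lie bialgebra $\fg$, let $\fg^\theta$ be the Lie bialgebra over $\K\hb$ with operations $\mu+\sum\hbar^k\mu_k$ and $\delta+\sum\hbar^k\delta_k$. Then $(\fg^\theta)^{\theta'}=\fg^{\theta\theta'}$. The rule $(\theta\cdot Q)(\fg)=Q(\fg^\theta)$ defines a left action of $\Out$ on equivalence classes of quantizations.

Let $\Aut_w$ consist of the $\theta$ with $\mu_k=\delta_k=0$ for $k<w$. For such $\theta$ the pair $(\mu_w,\delta_w)$ is a derivation of $\LB$ of genus $w$. We write $\bar\theta$ for its class in the space $\out^w$ of such derivations modulo inner ones. We need three facts.

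\begin{itemize}
\item[(Q1)] Every $Q$ is an equivalence from the category of Lie bialgebras over $\K\hb$ to that of quantized universal enveloping algebras \cite[Theorem 2.1]{EK2}, \cite[\S4.4]{EE}.
\item[(Q2)] For any $Q,Q'$ there is $\theta\in\Aut$ with $Q'\sim\theta\cdot Q$.
\item[(Q3)] $\dim\out^w=\dim\grt^w$ for all $w\geq1$.
\end{itemize}

Fact (Q2) is a form of the torsor theorem of \cite[\S4.3]{EE}. That theorem says that $Q'$ is obtained by applying $Q$ to another universal co-Poisson Hopf structure on $\odot^\bullet\fg\hb$, equal to the standard one modulo $\hbar$. By the Milnor--Moore theorem, this is the enveloping algebra of its primitive part, which projects isomorphically onto $\fg\hb$. The resulting bracket and cobracket define $\theta$. The power of $\hbar$ equals the genus, because every step is invariant under $(\hbar,\delta)\mapsto(s\hbar,s^{-1}\delta)$.

For (Q3), note that $\out^w$ is the genus $w$ part of $H^0(\mathrm{Der}(\wLB_\infty))$. By \cite[Theorem 1.2.1]{MW2}, \cite{Wi2} and \cite{Wi1} respectively, this is isomorphic to the $w$-loop part of $H^0(\mathsf{GC}^{or}_3)$, to the $w$-loop part of $H^0(\mathsf{GC}_2)$, and to $\grt^w$.

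\subsection{The Etingof--Kazhdan functor}\label{ss:EK}
A {\em Drinfeld--Yetter module} over $\fg$ is a left module $V$ with a right Lie coaction $\pi^*(v)=v_0\ot v_1\in V\ot\fg$ such that
$$
\pi^*(\xi v)=\xi v_0\ot v_1+v_0\ot[\xi,v_1]+\xi'v\ot\xi'',\qquad \xi\in\fg,\quad\delta\xi=\xi'\ot\xi'' .
$$
For a comodule $C$, the induced module $U\fg\ot C$ is a Drinfeld--Yetter module. A module map out of it respects coactions as soon as it does so on $C$. In any Drinfeld--Yetter module, the submodule generated by a subcomodule is again a subcomodule.

Put $r(v\ot v')=v'_1v\ot v'_0$ and $t=r+r^{2,1}$. Let $\DY^\Phi_\fg$ be the category of Drinfeld--Yetter modules, with scalars extended to $\K\hb$, with braiding $(12)\,e^{\hbar t/2}$ and with associativity constraint
$$
\Phi(\hbar t_{12},\hbar t_{23}):(V\ot V')\ot V''\lon V\ot(V'\ot V'').
$$

A {\em Yetter--Drinfeld module} over a Hopf algebra $H$ is a left module with a right coaction $\rho(v)=v_{(0)}\ot v_{(1)}$ such that $\rho(hv)=h_{(2)}v_{(0)}\ot h_{(3)}v_{(1)}S^{-1}(h_{(1)})$. The coaction on a tensor product and the braiding are
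$$
\rho(v\ot v')=v_{(0)}\ot v'_{(0)}\ot v'_{(1)}v_{(1)},\qquad \sigma(v\ot v')=v'_{(0)}\ot v'_{(1)}v .
$$

The category $\DY^\Phi_\fg$ contains a coalgebra $M_-$ and a (topological) algebra $M_+^*$, whose structure maps do not depend on $\Phi$. Put
$$
\cF(V)=\Hom(M_-,M_+^*\ot V)\cong V\hb .
$$
By definition $Q_\Phi(\fg)=\cF(M_-)$. Its product and coproduct are built from the coproduct of $M_-$, the product of $M_+^*$, and the constraints of $\DY^\Phi_\fg$. The following properties are in \cite[\S1.4]{EK2}, \cite[\S4]{EK6} and \cite[\S\S2, 6]{AT}.

\begin{itemize}
\item[(E1)] $\cF$ is a braided tensor functor from $\DY^\Phi_\fg$ to Yetter--Drinfeld modules over $Q_\Phi(\fg)$. Its tensor structure $J_{V,V'}:\cF V\ot\cF V'\to\cF(V\ot V')$ satisfies $J\equiv\Id$ and $J_{V,\K}=\Id$. The action on $\cF V=V\hb$ reduces modulo $\hbar$ to the given one, and $\rho=\Id\ot1+\hbar\pi^*$ modulo $\hbar^2$.
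\item[(E2)] The action, the coaction and $J$ are given by universal formulas, in which the coefficient of $\hbar^k$ contains $k$ cobrackets and coactions in total. Hence they respect gradings, and they commute with morphisms of pairs $(\fg,V)\to(\fg',V')$. If $\delta=0$ then $Q_\Phi(\fg)=U\fg\hb$. If also $\pi^*=0$, then $\cF V$ has the original action and the trivial coaction.
\item[(E3)] If the bracket and cobracket of $\fg$ vanish, then $\Phi$ acts trivially and the formulas reduce to the following: the action is unchanged, $\rho=\exp(\hbar\pi^*)$, and $J=e^{\hbar r/2}$.
\end{itemize}

\section{\bf A Lie bialgebra which detects the associator}\label{s:example}

\subsection{A family of Lie bialgebras}
Let $\fk$ be a Lie algebra over $\K$, and let $\al,\be\in\fk\hb$ be non-zero modulo $\hbar$. Put $\ga=\al+\be$. Let $\fG(\fk;\al,\be)$ be the Lie algebra generated by $\fk$ and $x,y,z$, with relations $[\al,x]=[\be,y]=0$. Define
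\begin{equation}\label{eq:cobracket}
\delta|_\fk=0,\qquad\delta x=x\wedge\al,\qquad\delta y=y\wedge\be,\qquad\delta z=z\wedge\ga+x\wedge y .
\end{equation}
These formulas respect the relations, so they extend to a $1$-cocycle. The co-Jacobi identity holds on the generators, because (\ref{eq:cobracket}) reads $\delta T_{ij}=\sum_kT_{ik}\wedge T_{kj}$ for
$$
T=\begin{pmatrix}0&x&z\\0&\al&y\\0&0&\ga\end{pmatrix}.
$$
As a Lie algebra, $\fG(\fk;\al,\be)$ is the semidirect product of $\fk$ with the free Lie algebra on the $\fk$-module
$$
(U\fk/U\fk\,\al)\cdot x\ \oplus\ (U\fk/U\fk\,\be)\cdot y\ \oplus\ U\fk\cdot z .
$$
It is topologically free, since $U\fk$ has no zero divisors. We give $\fk,x,y,z$ the bidegrees $(0,0),(1,0),(0,1),(1,1)$.

The Lie bialgebra of the Main Theorem is $\fG=\fG(\K e\ltimes\ff;a,b)$. In both $\ff$ and $\K e\ltimes\ff$ the centralizer of $a$ is $\K a$, and that of $b$ is $\K b$.

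\subsubsection{\bf Lemma}\label{l:eigen}
{\em Suppose that the centralizer of $a\in\fk$ is $\K a$. Let $V=U\fk/U\fk\,a$, with generator $v$ and coaction $\pi^*(qv)=q_{(1)}v\ot\ad(q_{(2)})a$. Put $\partial u=\pi^*u-u\ot a$. Then $\ker\partial=\K v$. If $\partial u\in v\ot\fk$, then $u\in\K v+\eta v$ for some $\eta\in\fk$, and $\partial u=v\ot[\eta,a]$.}

\begin{proof}
The map $\partial$ lowers the Poincar\'e--Birkhoff--Witt filtration by one. On the associated graded space it is the de Rham differential $\odot^n(\fk/\K a)\to\odot^{n-1}(\fk/\K a)\ot\fk/\K a$, followed by the injection $[\,\cdot\,,a]:\fk/\K a\to\fk$. This composite is injective for $n\geq1$.
\end{proof}

\subsection{Its quantization}

\subsubsection{\bf Theorem}\label{t:presentation}
{\em Put
$$
K=\Phi(\hbar\al,-\hbar\ga)\,e^{\hbar\al}\,\Phi(\hbar\al,-\hbar\ga)^{-1},\qquad L=e^{\hbar\ga}K^{-1}.
$$
The algebra $Q_\Phi(\fG(\fk;\al,\be))$ is generated by the Hopf subalgebra $U\fk\hb$ and elements $X\equiv x$, $Y\equiv y$, $Z\equiv z$, with defining relations
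\begin{equation}\label{eq:qrel}
[\hbar^{-1}\log K,X]=[\hbar^{-1}\log L,Y]=0 .
\end{equation}
Its coproduct is given by}
\begin{equation}\label{eq:qcop}
\begin{gathered}
\Delta X=1\ot X+X\ot K,\qquad\Delta Y=1\ot Y+Y\ot L,\\
\Delta Z=1\ot Z+Z\ot LK+\hbar\,X\ot YK .
\end{gathered}
\end{equation}

\begin{proof}
{\em Step 1: reduction to the free case.} Let $\fg=\fG(\ff;a,b)$ and $H=Q_\Phi(\fg)$. It is enough to find $X\equiv x$, $Y\equiv y$, $Z\equiv z$ in $H$ which satisfy (\ref{eq:qrel}) and (\ref{eq:qcop}) for $(\al,\be)=(a,b)$. Indeed, the morphism $\fg\hb\to\fG(\fk;\al,\be)$ then provides such elements in general. The complete algebra presented by (\ref{eq:qrel}) thus maps to $Q_\Phi(\fG(\fk;\al,\be))$. This map is bijective modulo $\hbar$ and its target is topologically free, so it is bijective.

We shall construct the elements with $K,L$ replaced by
$$
K'=e^{-\hbar c/2}Ke^{\hbar c/2},\qquad L'=e^{-\hbar c/2}Le^{\hbar c/2}.
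$$
Conjugation by the group-like element $e^{\hbar c/2}$ then finishes the proof.

\sip

{\em Step 2: some modules.} Let $E$ be the Drinfeld--Yetter module over $\fg$ generated by $o,v_a,v_c$, of bidegrees $(0,0),(1,0),(1,1)$, with
$$
\pi^*o=0,\qquad\pi^*v_a=o\ot x+v_a\ot a,\qquad\pi^*v_c=o\ot z+v_a\ot y+v_c\ot c,
$$
and with relations $\fg\,o=0$, $a\,v_a=0$. These relations span a subcomodule of the induced module, because $[a,x]=0$. Similarly, let $E'$ be generated by $o',v_b$, of bidegrees $(0,0),(0,1)$, with
$$
\pi^*o'=0,\qquad\pi^*v_b=o'\ot y+v_b\ot b,\qquad\fg\,o'=0,\qquad b\,v_b=0 .
$$
Let $E_1\subset E$ be generated by $o$ and $v_a$. Put
$$
N_a=E_1/\K o,\qquad N_b=E'/\K o',\qquad N_c=E/E_1 .
$$
The components of lowest bidegree of these three modules are
$$
V_a=U\ff/U\ff\,a,\qquad V_b=U\ff/U\ff\,b,\qquad V_c=U\ff .
$$
They are Drinfeld--Yetter modules over $\ff$. By (E2), the functor $\cF$ may be computed on them over $\ff$.

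There is a morphism
$$
\phi:E\lon N_a\ot E',\qquad o\mapsto0,\quad v_a\mapsto v_a\ot o',\quad v_c\mapsto v_a\ot v_b .
$$
It induces a morphism $\iota:V_c\to V_a\ot V_b$ over $\ff$.

Let $W=U\ff$ be the regular module with zero coaction. Apply (E2) and (E3) to the one-dimensional Lie bialgebras $\K a$, $\K b$, $\K c$. We obtain, in $\cF V_a$, $\cF V_b$, $\cF V_c$ and $\cF(W\ot V_c)$ respectively,
\begin{equation}\label{eq:abelian}
a\,v_a=0,\qquad b\,v_b=0,\qquad\rho(v_c)=v_c\ot e^{\hbar c},\qquad J(q\ot v_c)=e^{\hbar c/2}q\ot v_c .
\end{equation}

\sip

{\em Step 3: monodromy.} In this step we work over $\ff$. Put
$$
\zeta=J^{-1}\iota(v_c)\in\cF V_a\ot\cF V_b .
$$
Number the factors of $W\ot V_a\ot V_b$ by $0,1,2$. The isomorphism
$$
J'=J_{W,V_a\ot V_b}\circ(\Id\ot J_{V_a,V_b})
$$
intertwines the double braiding $\sigma^2\ot\Id$ of $\cF W$ and $\cF V_a$ with the operator
$$
\mathsf b=\Phi(\hbar t_{01},\hbar t_{12})\,e^{\hbar t_{01}}\,\Phi(\hbar t_{01},\hbar t_{12})^{-1}.
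$$
The sum $t_{01}+t_{02}+t_{12}$ commutes with each $t_{ij}$. So we may replace $t_{12}$ by $-t_{01}-t_{02}$ in this formula. On the subspace $W\ot v_a\ot v_b$ the operators $t_{01}$ and $t_{02}$ are left multiplication by $a$ and by $b$. Hence $\mathsf b$ acts there as left multiplication by $K$.

By (\ref{eq:abelian}) and the naturality of $J$, we have $J'(q\ot\zeta)=e^{\hbar c/2}q\ot v_a\ot v_b$. Therefore
$$
(\sigma^2\ot\Id)(1\ot\zeta)=K'\ot\zeta .
$$
The coaction on $\cF W$ is trivial, so $\sigma^2(1\ot v)=v_{(1)}\ot v_{(0)}$ for $v\in\cF V_a$. Thus $\zeta$ is an eigenvector, with eigenvalue $K'$, of the coaction on the factor $\cF V_a$.

\sip

{\em Step 4: eigenvectors.} The solutions $v\in\cF V_a$ of $\rho(v)=v\ot K'$ form a saturated $\K\hb$-submodule. Since $K'=1+\hbar a$ modulo $\hbar^2$, Lemma \ref{l:eigen} shows that its reduction modulo $\hbar$ lies in $\K v_a$. It is non-zero by Step 3, so it is generated by one vector $u\equiv v_a$. Expanding $\zeta$ in a basis of $V_b$, we find
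$$
\zeta=u\ot u',\qquad u'\equiv v_b .
$$
By (\ref{eq:abelian}) the total coaction on $\zeta$ has eigenvalue $e^{\hbar c}=L'K'$. Hence $\rho(u')=u'\ot L'$ in $\cF V_b$.

The element $\al'=\hbar^{-1}\log K'\in\ff\hb$ is primitive. So in any Yetter--Drinfeld module
\begin{equation}\label{eq:prim}
\rho(\al'v)=\al'v_{(0)}\ot v_{(1)}+v_{(0)}\ot[\al',v_{(1)}] .
\end{equation}
It follows that $\al'u$ is again a $K'$-eigenvector, hence a multiple of $u$. By (\ref{eq:abelian}) the module $\cF V_a$ is isomorphic to $(U\ff/U\ff\,a)\hb$. It therefore has a linear functional which vanishes on $\ff\cdot\cF V_a$ and is invertible on $u$. This forces $\al'u=0$. In the same way $(\hbar^{-1}\log L')\,u'=0$.

\sip

{\em Step 5: the generators.} Regard $u$ as an element of $\cF E$ of bidegree $(1,0)$, and $u'$ as an element of $\cF E'$ of bidegree $(0,1)$. By (E1) and the bigrading,
$$
\rho(u)=o\ot\hbar X+u\ot K',\qquad\rho(u')=o'\ot\hbar Y+u'\ot L'
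$$
for some $X\equiv x$ and $Y\equiv y$. Formula (\ref{eq:prim}) with $\al'u=0$ gives $[\al',X]=0$. The relation for $Y$ is obtained likewise.

Consider the morphism $\tilde\phi=J^{-1}\phi:\cF E\to\cF N_a\ot\cF E'$. On $\cF E_1$ it is the projection to $\cF N_a$ tensored with $o'$, so its kernel there is $\K\hb\,o$. By the bigrading, $\tilde\phi(v_c)=u\ot u'+\tilde\phi(n)$ for some $n\in\hbar\,\cF E_1$ of bidegree $(1,1)$. Put $u''=v_c-n$. Then $\tilde\phi(u'')=u\ot u'$, and in $\cF N_a\ot\cF E'$ we have
$$
\rho(u\ot u')=u\ot u'\ot L'K'+u\ot o'\ot\hbar YK' .
$$
So the element $\rho(u'')-u''\ot L'K'-u\ot\hbar YK'$ is killed by $\tilde\phi\ot\Id$. By (\ref{eq:abelian}) it also lies in $\cF E_1\ot H$. Hence
$$
\rho(u'')=o\ot\hbar Z+u\ot\hbar YK'+u''\ot L'K',
$$
and $Z\equiv z$ by (E1). Coassociativity of $\rho$ on $u$, $u'$ and $u''$ gives (\ref{eq:qcop}).
\end{proof}

From now on $\fk=\K e\ltimes\ff$. For a pair $p=(\al,\be)$ congruent to $p_0=(a,b)$ modulo $\hbar$, put $\fG_p=\fG(\fk;\al,\be)$. This is a deformation of $\fG$. We write $\simeq$ for an isomorphism of deformations which is the identity modulo $\hbar$.

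For $g$ an associator or an element of $GRT_1$, put
$$
\tau_g(\al,\be)=(\tilde\al,\ga-\tilde\al),\qquad\tilde\al=g(\hbar\al,-\hbar\ga)\,\al\,g(\hbar\al,-\hbar\ga)^{-1}.
$$
The definition of $*$ gives $\tau_{\Phi*g}=\tau_\Phi\tau_g$ and $\tau_{g'*g}=\tau_{g'}\tau_g$. The presentation in Theorem \ref{t:presentation} depends only on $\tau_\Phi(p)$. This proves the following.

\subsubsection{\bf Corollary}\label{c:equiv}
{\em For every associator $\Phi$, every $g\in GRT_1$ and every $p$, one has $Q_{\Phi*g}(\fG_p)\simeq Q_\Phi(\fG_{\tau_gp})$.}

\subsection{Its deformations}
Let $\sT(\fG)$ be the vector space of first order deformations of the Lie bialgebra $\fG$, modulo trivial ones. A deformation has {\em order at least $w$} if it can be identified with $\fG\hb$ in such a way that its operations are constant modulo $\hbar^w$. Their coefficients of $\hbar^w$ then define a class $\cl_w\in\sT(\fG)$.

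This class depends only on the deformation up to $\simeq$. Indeed, let $\varphi\equiv\Id$ relate two structures which are constant modulo $\hbar^w$. Then $\log\varphi$ is congruent modulo $\hbar^w$ to $\xi=\sum_{0<k<w}\hbar^k\xi_k$, where each $\xi_k$ is a derivation of the Lie bialgebra $\fG$. Transport by $e^\xi$ leaves the coefficients of $\hbar^w$ unchanged. Transport by $\varphi e^{-\xi}$, which is the identity modulo $\hbar^w$, changes them by a coboundary.

\subsubsection{\bf Proposition}\label{p:lambda}
{\em For each $w$ there is an injective linear map $\lambda_w:\grt^w\to\sT(\fG)$ with the following property. If $g=1+\psi+\cdots\in GRT_1$, where $\psi\in\grt^w$ and the dots have degree $>w$, then $\fG_{\tau_gp_0}$ has order at least $w$ and $\cl_w=\lambda_w(\psi)$.}

\begin{proof}
Modulo $\hbar^{w+1}$ we have $\tau_gp_0=(a+\hbar^w\dot a,\,b+\hbar^w\dot b)$, where
$$
\dot a=-\dot b=[\psi(a,-c),a].
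$$
Let $\lambda_w(\psi)$ be the class of the first order deformation $\fG(\fk;a+\epsilon\dot a,b+\epsilon\dot b)$, with $\epsilon^2=0$. It is linear in $\psi$ and has the stated property. Assume that it vanishes. We must show that $\psi=0$.

The deformation is bigraded, so it admits a trivialization which preserves bidegrees. On $\fk$ the trivialization is $1-\epsilon\xi$, for a derivation $\xi$ of $\fk$. It sends $x,y,z$ to elements $x+\epsilon x_1$, $y+\epsilon y_1$, $z+\epsilon z_1$ of $\fG[\epsilon]$. These satisfy (\ref{eq:cobracket}) with
$$
\al=a+\epsilon(\dot a-\xi a),\qquad\be=b+\epsilon(\dot b-\xi b).
$$
Lemma \ref{l:eigen}, applied to the equations for $x$ and $y$, gives $\eta_1,\eta_2\in\fk$ such that
$$
x_1\in\K x+[\eta_1,x],\qquad y_1\in\K y+[\eta_2,y],\qquad\dot a-\xi a=[\eta_1,a],\qquad\dot b-\xi b=[\eta_2,b].
$$

Let $\delta':\fG_{11}\to\fG_{10}\ot\fG_{01}$ be the indicated component of $\delta$. It is $\fk$-equivariant. The equation for $z$ gives
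$$
\delta'z_1=x_1\ot y+x\ot y_1 .
$$
Define
$$
\chi:\fG_{10}\ot\fG_{01}\lon U\fk/(a\,U\fk+U\fk\,b),\qquad\chi(q\cdot x\ot q'\cdot y)=S(q)q' ,
$$
where the dot is the adjoint action. The map $\chi$ vanishes on $\fk\cdot(\fG_{10}\ot\fG_{01})$. The $\fk$-module $\fG_{11}$ is generated by $z$ and the elements $[q\cdot x,y]$. We have $\chi\delta'z=1$. The cocycle identity gives
$$
\delta'[q\cdot x,y]=(bq)\cdot x\ot y+q_{(1)}\cdot x\ot[q_{(2)}\cdot a,y],
$$
and $\chi$ sends this to $-S(q)b+aS(q)=0$. Thus $\chi\delta'(\fG_{11})=\K$. Applying this to $z_1$ we get
$$
\eta_2-\eta_1\in\K+a\,U\fk+U\fk\,b .
$$

Take a Poincar\'e--Birkhoff--Witt basis in which $a$ comes first and $b$ last. It shows that $\eta_2-\eta_1\in\K a+\K b$. We may change $\eta_1$ by a multiple of $a$ and $\eta_2$ by a multiple of $b$, so we may assume $\eta_1=\eta_2$. Hence some derivation $\xi$ of $\fk$ satisfies $\xi a=\dot a$ and $\xi c=0$.

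The operator $\ad_e$ grades $\fk$. We may replace $\xi$ by its component of degree $w$. Then $w\xi=[\ad_e,\xi]=-\ad_{\xi e}$, so $\xi=\ad_\eta$ with $\eta\in\ff$ of degree $w\geq3$. The centralizer of $c$ in $\ff$ is $\K c$, so $\eta=0$. Therefore $[\psi(a,-c),a]=0$, and $\psi=0$.
\end{proof}

\section{\bf Finite-dimensional Lie bialgebras}\label{s:fd}

In this section $\fd$ is a finite-dimensional Lie algebra with a non-degenerate invariant symmetric form, and $t\in\fd\ot\fd$ is the inverse of the form.

\subsection{A filtration}

\subsubsection{\bf Lemma}\label{l:filt}
{\em There is an orthogonal decomposition into ideals $\fd=\fs\oplus\fq$, with $t=t^\fs+t^\fq$, which has the following properties.
\begin{itemize}
\item[(a)] $\fs$ is semisimple, and the nilradical $\fn$ of $\fq$ contains its orthogonal $\fn^\perp\subset\fq$.
\item[(b)] $\fq$ has a finite decreasing filtration $\fq^{\geq s}$, indexed by rational numbers $s\geq0$, such that
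$$
\fq^{\geq0}=\fq,\quad\fq^{\geq s}=0\ \text{ for } s>1,\quad[\fq^{\geq s},\fq^{\geq s'}]\subset\fq^{\geq s+s'},\quad t^\fq\in(\fq\ot\fq)^{\geq1}.
$$
\end{itemize}}

\begin{proof}
Let $\fs$ be the largest semisimple ideal and $\fq$ its centralizer. Then $\fd=\fs\oplus\fq$, and the sum is orthogonal because $\fs=[\fs,\fs]$.

Let $\fr$ be the radical of $\fq$. Since $[\fq,\fr]\subset\fn$, invariance of the form gives $[\fn^\perp,\fr]=0$. So the radical of the ideal $\fn^\perp$ is central in it, and $\fn^\perp$ is reductive. Its derived algebra is a semisimple ideal of $\fq$, hence zero. Thus $\fn^\perp$ is an abelian ideal, and $\fn^\perp\subset\fn$.

Put $\fn^0=\fq$, $\fn^1=\fn$, and $\fn^{i+1}=[\fn,\fn^i]$ for $i\geq1$. Put $\fz_j=(\fn^{j+1})^\perp$ for $j\geq0$, and $\fz_j=0$ for $j<0$. Then $[\fn^i,\fn^{i'}]\subset\fn^{i+i'}$. By invariance of the form, $[\fn^i,\fz_j]\subset\fz_{j-i}$. Define
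$$
\fq^{\geq s}=\sum\ \fn^i\cap\fz_j,\qquad\text{the sum over } i,j\geq0 \text{ with } i+j>0 \text{ and } \frac{i}{i+j}\geq s .
$$
The first two properties in (b) are clear.

The bracket of $\fn^i\cap\fz_j$ and $\fn^{i'}\cap\fz_{j'}$ lies in $\fn^{i+i'}\cap\fz_k$, where $k=\min(j-i',\,j'-i)$. It is zero if $k<0$. If $k\geq0$, then
$$
\frac{i+i'}{i+i'+k}=\frac{i+i'}{\min(i+j,\,i'+j')}\geq\frac{i}{i+j}+\frac{i'}{i'+j'} .
$$
This proves the third property.

Choose a basis of $\fq$ adapted to both flags $\fn^\bullet$ and $\fz_\bullet$. Suppose that a basis vector lies in $\fn^i\setminus\fn^{i+1}$ and in $\fz_j\setminus\fz_{j-1}$. Then $i+j>0$, since $\fz_0\subset\fn^1$. The dual basis vector is orthogonal to $\fn^{i+1}$ and to $\fz_{j-1}$, so it lies in $\fn^j\cap\fz_i$. As $\frac{i}{i+j}+\frac{j}{i+j}=1$, the last property follows.
\end{proof}

We extend the filtration to $\fd$ by placing $\fs$ in degree $0$. It induces filtrations on $U\fd$, on its quotients and on their tensor powers.

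\subsection{Infinitesimal twists}
For a coalgebra with a group-like element $1$, the cobar differential begins with
$$
du=1\ot u-\Delta u+u\ot1,\qquad df=f^{2,3}-f^{12,3}+f^{1,23}-f^{1,2}.
$$
For the coalgebra $\odot^\bullet V$ the cohomology is $\wedge^\bullet V$, and a cocycle is a coboundary exactly when its antisymmetrization vanishes \cite[\S2]{D1}. If $\dim V<\infty$, complete reducibility gives a $GL(V)$-equivariant linear choice of primitives for all coboundaries.

Fix $\psi\in\grt^w$, so that $w\geq3$. The element $\psi(t^\fq_{12},t^\fq_{23})$ of $(U\fq)^{\ot3}$ is invariant and has filtration at least $w$. It is a cocycle by the pentagon equation, and its antisymmetrization vanishes by (\ref{eq:grt}). Symmetrization $\odot^\bullet\fq\to U\fq$ is an isomorphism of filtered coalgebras and of $\fq$-modules. The equivariant choice of primitives therefore gives an invariant element $f_\fq$ with
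$$
df_\fq=\psi(t^\fq_{12},t^\fq_{23}),\qquad f_\fq\in(U\fq\ot U\fq)^{\geq w}.
$$
The elements $f_\fq^{2,1}$ and $(-1)^{w-1}(S\ot S)f_\fq$ have the same properties. After averaging we may assume that both are equal to $f_\fq$.

Choose $f_\fs\in U\fs\ot U\fs$ in the same way, with no condition on the filtration. Put $f=f_\fs+f_\fq$. Since $\psi$ is a Lie polynomial and $[\fs,\fq]=0$, the element $f$ is invariant and
\begin{equation}\label{eq:f}
df=\psi(t_{12},t_{23}),\qquad f^{2,1}=f,\qquad(S\ot S)f=(-1)^{w-1}f .
\end{equation}

\subsubsection{\bf Proposition}\label{p:lagr}
{\em Let $\fg\subset\fd$ be a Lagrangian subalgebra, and let $M$ be the coalgebra $U\fd/U\fd\,\fg$. There is a $\fg$-invariant element $u\in M$ with $du=f\cdot(1\ot1)$.}

\begin{proof}
This is a system of linear equations for $u$, so we may assume that $\K$ is algebraically closed.

\sip

{\em Step 1: the structure of $\fg$.} Let $\fc\subset\fs$ and $\fc'\subset\fq$ be the projections of $\fg$. Their orthogonals, in $\fs$ and $\fq$ respectively, are $\fc^\perp=\fg\cap\fs$ and $\fc'^\perp=\fg\cap\fq$. These are ideals of $\fc$ and $\fc'$. There is an isomorphism of Lie algebras
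$$
\fl:=\fc/\fc^\perp\ \cong\ \fg/(\fc^\perp\oplus\fc'^\perp)\ \cong\ \fc'/\fc'^\perp .
$$

Let $\fp=\fm\oplus\fu$ be minimal among the parabolic subalgebras of $\fs$ which contain $\fc$, with Levi factor $\fm$ and nilpotent radical $\fu$. Then $\fu=\fp^\perp\subset\fc^\perp\subset\fc$. Hence $\fc=\fc_0\oplus\fu$ with $\fc_0=\fc\cap\fm$. By minimality, $\fc_0$ lies in no proper parabolic subalgebra of $\fm$. By the theorem of Borel and Tits \cite{BT}, a connected subgroup of a reductive group with non-trivial unipotent radical lies in a proper parabolic subgroup. So the algebraic hull of $\fc_0$ is reductive, and $\fc_0$ acts completely reducibly on $\fs$. In particular its quotient $\fl$ is reductive.

The image of $\fc'\cap\fn$ in $\fc'/\fc'^\perp$ is a nilpotent ideal. It contains its own orthogonal, because $\fn^\perp\subset\fn$. Nilpotent ideals of a reductive Lie algebra are central. So the centre of $\fl$ contains its orthogonal, which is $[\fl,\fl]$. It follows that $\fl$ is abelian.

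\sip

{\em Step 2: two cocycles.} Let $N=U\fs/U\fs\,\fc^\perp$. We have
$$
t^\fs\in\fc\ot\fc+\fc^\perp\ot\fs+\fs\ot\fc^\perp ,
$$
and $\fc^\perp$ kills the subspace $U\fc\cdot1\subset N$. So the operators $t^\fs_{ij}$ preserve $(U\fc\cdot1)^{\ot3}$ and act on it through the commutative algebra $(U\fl)^{\ot3}$. Hence $\psi(t^\fs_{12},t^\fs_{23})$ kills $1^{\ot3}$. This says that the image $\bar f_\fs$ of $f_\fs$ in $N\ot N$ is a cocycle. The same argument with $\fc'$ shows that the image $\bar f_\fq$ of $f_\fq$ in $M\ot M$ is a cocycle. Both are symmetric, so both are coboundaries.

\sip

{\em Step 3: the semisimple part.} Choose $h$ in the centre of $\fm$ whose eigenvalues on $\fu$ are positive integers. The Lie algebra $\fc+\K h$ normalizes $\fc^\perp$. It therefore acts on $N$ by the adjoint action, which commutes with $d$ and kills $\bar f_\fs$. The subalgebra $\fc_0+\K h$ acts completely reducibly. So $\bar f_\fs=du_\fs$ for some $u_\fs\in N$ killed by $\fc_0$ and by $h$.

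Since $\fu\subset\fc^\perp$, all eigenvalues of $h$ on $N$ are non-positive. Hence $\fu$ kills $u_\fs$ too, and $u_\fs$ is $\fc$-invariant. Under the coalgebra map $N\to M$, the action of $\xi\in\fg$ on $M$ corresponds to the adjoint action of its projection to $\fc$. So the image of $u_\fs$ in $M$ is $\fg$-invariant.

\sip

{\em Step 4: the remaining part.} Choose a basis of $\fd$ adapted both to the filtration and to $\fg$. Ordered monomials in the basis vectors outside $\fg$ identify $M$ with $\odot^\bullet(\fd/\fg)$ as a filtered coalgebra. The latter is graded by the filtration degrees of the basis vectors. Since $\bar f_\fq$ has filtration at least $w$, we get $\bar f_\fq=du_\fq$ with $u_\fq\in M^{\geq w}$.

For $\xi\in\fg$ we have $d(\xi u_\fq)=\xi\cdot\bar f_\fq=0$. So $\xi u_\fq$ is a primitive element of $M^{\geq w}$. The primitive elements form $\fd/\fg$, whose degrees are at most $1$. As $w>1$, we conclude that $\xi u_\fq=0$. The element $u=u_\fs+u_\fq$ has the required properties.
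\end{proof}

\subsection{Independence of the associator}

\subsubsection{\bf Theorem}\label{t:fd}
{\em If $\fg$ is a finite-dimensional Lie bialgebra over $\K$, then $Q_\Phi(\fg)\simeq Q_{\Phi'}(\fg)$ for all associators $\Phi,\Phi'$.}

\begin{proof}
Any $\Phi'$ is the limit of the associators $\Phi*\Exp(\psi_3)*\cdots*\Exp(\psi_w)$, for suitable $\psi_w\in\grt^w$. So it is enough to treat $\Phi'=\Phi*\Exp(\psi)$ with $\psi\in\grt^w$, and to find an isomorphism equal to the identity modulo $\hbar^w$. The composite of these isomorphisms then converges.

Let $\fd=\fg\oplus\fg^*$ be the double. Drinfeld--Yetter modules over $\fg$ are $\fd$-modules. We have $M_-=U\fd/U\fd\,\fg^*$, and $M_+^*$ is the algebra dual to the coalgebra $M_+=U\fd/U\fd\,\fg$.

Take $f$ as in (\ref{eq:f}), and put
$$
P=f^{1,2}+f^{12,3},\qquad P'=f^{2,3}+f^{1,23},\qquad\Xi=e^{\hbar^wf}.
$$
Then $\psi(t_{12},t_{23})=P'-P$. An invariant element of $U\fd\ot U\fd$ commutes with $t$, since $2t=\Delta C-C\ot1-1\ot C$ for the Casimir element $C$. Hence $[P,t_{12}]=[P',t_{23}]=0$, and so $[P,t_{23}]=[t_{23},\psi(t_{12},t_{23})]$.

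Now evaluate all series at $(A,B)=(\hbar t_{12},\hbar t_{23})$. The derivation $D_\psi$ becomes $\hbar^w\ad_P$, and (\ref{eq:flow}) becomes $d\Phi_s/ds=\hbar^w(P'\Phi_s-\Phi_sP)$. Therefore
$$
\Phi'=e^{\hbar^wP'}\,\Phi\,e^{-\hbar^wP}=\Xi^{2,3}\,\Xi^{1,23}\,\Phi\,(\Xi^{1,2}\,\Xi^{12,3})^{-1}.
$$
Moreover $\Xi$ is symmetric and commutes with $t$. So the identity functor, with the tensor structure given by $\Xi$, is a braided equivalence $\DY^\Phi_\fg\to\DY^{\Phi'}_\fg$. It turns the coalgebra $(M_-,\Delta)$ into $(M_-,\Xi\Delta)$, and the algebra $(M_+^*,m)$ into $(M_+^*,m\,\Xi^{-1})$.

Apply Proposition \ref{p:lagr} to $\fg^*\subset\fd$, and let $\hat u$ be the endomorphism of the $\fd$-module $M_-$ with $\hat u(1)=u$. Then
$$
(\hat u\ot\Id+\Id\ot\hat u-f)\circ\Delta=\Delta\circ\hat u,
$$
because both sides are module maps and they agree on $1$. The three operators in parentheses commute with each other. So $U=e^{\hbar^w\hat u}$ satisfies
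$$
(U\ot U)\circ\Delta=\Xi\circ\Delta\circ U .
$$
Thus $U$ is an isomorphism $(M_-,\Delta)\to(M_-,\Xi\Delta)$.

By (\ref{eq:f}), the same argument applies to $M_+$ with $-(S\ot S)f$ in place of $f$. Transposing it, we get an isomorphism $(M_+^*,m\,\Xi^{-1})\to(M_+^*,m)$.

The Hopf algebra $Q_\Phi(\fg)$ is determined by the braided category, the coalgebra $M_-$ and the algebra $M_+^*$. We have constructed an equivalence between these data for $\Phi$ and for $\Phi'$, equal to the identity modulo $\hbar^w$. It induces the required isomorphism.
\end{proof}

\section{\bf Classification of universal quantizations and formality maps}

\subsection{Automorphisms of the prop are detected by $\fG$}
Fix an associator $\Phi_0$. For $g\in GRT_1$ use (Q2) to choose $\theta_g\in\Aut$ with
$$
Q_{\Phi_0*g}\sim\theta_g\cdot Q_{\Phi_0}.
$$
By Corollary \ref{c:equiv} and (Q1),
\begin{equation}\label{eq:theta}
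(\fG_p)^{\theta_g}\simeq\fG_{\tau_gp}\qquad\text{for all } p .
\end{equation}

If $\theta\in\Aut_w$, then $\fG^\theta$ has order at least $w$. Its class is $\cl_w=\kappa_w(\bar\theta)$, where $\kappa_w:\out^w\to\sT(\fG)$ is the linear map which evaluates a derivation of the prop on $\fG$. Changing $\theta$ by an element of $\Inn$ does not change $\fG^\theta$ up to $\simeq$.

\subsubsection{\bf Proposition}\label{p:kappa}
{\em Let $w\geq1$ and $\theta\in\Aut$.
\begin{itemize}
\item[(a)] If $\fG^\theta$ has order at least $w$, then $\theta\in\Aut_w\Inn$.
\item[(b)] The map $\kappa_w$ is injective, and its image is $\lambda_w(\grt^w)$.
\item[(c)] If $\fG^\theta$ has order at least $w$ for every $w$, then $\theta\in\Inn$.
\end{itemize}}

\begin{proof}
Statement (a) is trivial for $w=1$. Assume it for some $w$. Let $\psi\in\grt^w$ and $g=\Exp(\psi)$. By (\ref{eq:theta}) and Proposition \ref{p:lambda}, the deformation $\fG^{\theta_g}$ has order at least $w$ and class $\lambda_w(\psi)$. By (a) we may take $\theta_g\in\Aut_w$. Then $\kappa_w(\bar\theta_g)=\lambda_w(\psi)$. So the image of $\kappa_w$ contains $\lambda_w(\grt^w)$. The latter space has dimension $\dim\grt^w$, which equals $\dim\out^w$ by (Q3). This proves (b) for $w$.

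Now let $\fG^\theta$ have order at least $w+1$. We may assume $\theta\in\Aut_w$. Then $\kappa_w(\bar\theta)=0$, so $\bar\theta=0$. Composing $\theta$ with conjugation by a suitable $1+\xi_w$, with $\xi_w$ of genus $w$, we move it into $\Aut_{w+1}$. This proves (a) for $w+1$.

In case (c) this step can be repeated indefinitely. The product of the elements $1+\xi_w$ converges, so $\theta$ is inner.
\end{proof}

\subsubsection{\bf Corollary}\label{c:faithful}
{\em Let $Q$ be a universal quantization. The Hopf algebras $Q(\fG^\theta)$ and $Q(\fG^{\theta'})$ are isomorphic if and only if $\theta=\theta'$ in $\Out$.}

\begin{proof}
By (Q1), an isomorphism of the Hopf algebras comes from an isomorphism $\fG^\theta\to\fG^{\theta'}$. Its reduction modulo $\hbar$ is an automorphism of $\fG$, hence also of $\fG^\theta$. Composing with the inverse of this automorphism gives $\fG^\theta\simeq\fG^{\theta'}$. So $\fG^{\theta\theta'^{-1}}$ is a trivial deformation, and Proposition \ref{p:kappa}(c) applies. The converse is clear.
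\end{proof}

In particular (\ref{eq:theta}) determines the class of $\theta_g$ in $\Out$, and this class does not depend on $\Phi_0$. So
\begin{equation}\label{eq:equivariance}
Q_{\Phi*g}\sim\theta_g\cdot Q_\Phi\qquad\text{for all }\Phi\text{ and } g .
\end{equation}

\subsubsection{\bf Proposition}\label{p:iso}
{\em The map $g\mapsto\theta_g$ is an anti-isomorphism $GRT_1\to\Out$.}

\begin{proof}
By (\ref{eq:theta}),
$$
\fG^{\theta_g\theta_{g'}}\simeq(\fG_{\tau_gp_0})^{\theta_{g'}}\simeq\fG_{\tau_{g'}\tau_gp_0}\simeq\fG^{\theta_{g'*g}} .
$$
So $\theta_{g'*g}=\theta_g\theta_{g'}$ in $\Out$.

If $g\neq1$, then $\fG^{\theta_g}$ is a non-trivial deformation by Proposition \ref{p:lambda}. Hence the map is injective.

Let $\theta\in\Aut$. We construct elements $g_w$ with $\theta\theta_{g_w}^{-1}\in\Aut_w\Inn$, starting from $g_1=1$. Given $g_w$, Proposition \ref{p:kappa} provides $\psi\in\grt^w$ such that $\theta_{\Exp(\psi)}$ and $\theta\theta_{g_w}^{-1}$ have representatives in $\Aut_w$ with the same class in $\out^w$. Then $g_{w+1}=g_w*\Exp(\psi)$ has the required property.

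The sequence $g_w$ converges to some $g$, and $g=g_w*h_w$ with $h_w$ equal to $1$ in degrees $<w$. By (\ref{eq:theta}) and Propositions \ref{p:lambda} and \ref{p:kappa}(a), we have $\theta_{h_w}\in\Aut_w\Inn$. Hence $\theta\theta_g^{-1}\in\Aut_w\Inn$ for every $w$. By Proposition \ref{p:kappa}(c), $\theta=\theta_g$ in $\Out$.
\end{proof}

\subsection{Proof of the Main Theorem \ref{main}}
By (Q2) and Corollary \ref{c:faithful}, the group $\Out$ acts freely and transitively on equivalence classes of universal quantizations, and these classes are separated by their values on $\fG$. By (\ref{eq:equivariance}) and Proposition \ref{p:iso}, the map $\Phi\mapsto Q_\Phi$ is an isomorphism of torsors. This proves (ii), and (i) for quantizations.

\sip

Let $\mathcal M$ be the set of homotopy classes of universal formality maps. By the Main Theorem of \cite{MW1}, the positive genus part of $H^0(\mathrm{Der}(\wLB_\infty))$ exponentiates to a group which acts transitively on $\mathcal M$ through automorphisms of $\wLB_\infty$. This group is $\Out$.

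Evaluating a formality map on $\fG$ gives a bialgebra whose isomorphism class depends only on the homotopy class of the map. The map $F_\Phi$ lifts $Q_\Phi$, so $\theta\cdot F_\Phi$ gives the bialgebra $Q_\Phi(\fG^\theta)$. By Corollary \ref{c:faithful} the composite
$$
\Out\lon\mathcal M\lon\{\text{isomorphism classes of bialgebras}\},\qquad\theta\mapsto\theta\cdot F_\Phi\mapsto Q_\Phi(\fG^\theta),
$$
is injective. The first arrow is surjective, so it is bijective and the second arrow is injective. By (\ref{eq:equivariance}), $F_{\Phi*g}$ is then homotopic to $\theta_g\cdot F_\Phi$. Together with Proposition \ref{p:iso} this proves (i) for formality maps.

\sip

By (i), any two universal quantizations are equivalent to $Q_\Phi$ and $Q_{\Phi'}$ for some associators $\Phi,\Phi'$. Item (iii) therefore follows from Theorem \ref{t:fd}. \hfill$\square$

\end{document}
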